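\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Alph{hyp}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sz}{\mathbb S_z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sD}{\mathsf D}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfj}{\mathsf j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
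\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Weak-strong uniqueness for the Boltzmann equation\\ without cutoff and for the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The spatially inhomogeneous Boltzmann equation with long-range interactions and the Landau equation have global solutions for large data in a very weak sense, the \emph{renormalized solutions with defect measure} of Villani and Alexandre--Villani. We prove that every such solution coincides with the classical solution with the same initial datum, as long as the latter exists. The result covers all inverse power laws, hard and soft, for the Boltzmann equation, and the Coulomb interaction for the Landau equation.

The proof is based on a relative energy inequality. It gives Lipschitz stability in a weighted $L^1$ norm, and uses only a one-sided inequality and an upper energy inequality for the weak solution. It also gives a rate for the grazing collision limit of renormalized solutions.
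\end{abstract}

\noindent{\bf AMS (MOS) subject classification:} 35Q20, 35A02, 35D30, 35D35, 82C40.

\section{Introduction}

This paper is concerned with the kinetic Cauchy problem
\begin{subequations}\label{PDE}
\begin{align}
&\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f\ge0 &&\text{in }\cZ:=(0,T)\times\Omega\times\R^3,\label{eq}\\
&f(0)=f_0&&\text{in }\Omega\times\R^3,
\end{align}
\end{subequations}
where $\Omega=\T^3$ or $\Omega=\R^3$. The unknown $f(t,x,v)$ is the density of particles with position $x$ and velocity $v$. The operator $Q$ acts on $v$ only. With $z:=v-v_*$, it is either the Boltzmann operator
\begin{equation}\label{QB}
Q_B(F,G)(v)=\int_{\R^3}\int_{\mathbb S^2}|z|^\gamma b(\cos\theta)\big(F(v_*')G(v')-F(v_*)G(v)\big)\dd\sigma\dd v_*,
\end{equation}
or the Landau operator
\begin{equation}\label{QL}
Q_L(F,G)(v)=\operatorname{div}_v\int_{\R^3}|z|^{\gamma+2}\,\Pi(z)\big(F(v_*)\nabla G(v)-G(v)\nabla F(v_*)\big)\dd v_*.
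\end{equation}
Here $v',v_*'=\frac12(v+v_*)\pm\frac12|z|\sigma$, the deviation angle is given by $\cos\theta=\sigma\cdot z/|z|$, and $\Pi(z)$ is the orthogonal projection onto $z^\perp$. As usual, $b$ is symmetrized so that $0<\theta\le\pi/2$. For long-range forces $b$ is not integrable at $\theta=0$. The Landau operator with $\gamma=-3$ describes Coulomb collisions in a plasma.

Both operators conserve mass and kinetic energy. Hence
\[
\cE(f):=\int_\Omega\int_{\R^3}(1+|v|^2)f\dd v\dd x
\]
is constant along smooth solutions.

\subsection*{Mathematical difficulties}

The physical bounds on $f$ do not suffice to define $Q(f,f)$ as a distribution. For integrable $b$, \textsc{DiPerna} and \textsc{Lions} \cite{DL} overcame this by writing an equation for concave functions $\beta(f)$. For long-range forces, the corresponding theory is due to \textsc{Villani} \cite{V96} and to \textsc{Alexandre} and \textsc{Villani} \cite{AV02,AV04}. Their solutions are global for large data, but $\beta(f)$ is only known to be a \emph{supersolution}. The gap is called the defect measure.

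Classical solutions exist for short times \cite{AMUXY,HST19,HST20}, and for all times near Maxwellians \cite{Guo,GS}. The question is whether the two theories describe the same object. Must a solution with defect measure equal the classical solution, while the latter exists?

For cutoff kernels, \textsc{Lions} \cite{Lions} obtained such a \emph{weak-strong uniqueness} theorem from $L^1$ inequalities. Without cutoff, there are uniqueness and stability results for the spatially homogeneous equations. We mention the weighted $L^1$ estimates of \cite{DM}, the Wasserstein estimates of \cite{FG,Fournier}, and the relative entropy argument of \cite{Tabary}. In the inhomogeneous case, the uniqueness theorems that we know compare two solutions which are both bounded or both in Sobolev-type spaces, as in \cite{AMUXY,HST19,HST20,Guo,GS}. To the best of our knowledge, the question has remained open for the solutions of \cite{V96,AV02,AV04}, even for smooth data close to equilibrium. There are three obstacles.
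\begin{enumerate}
\item The weak solution $f$ satisfies no equation from which that of the classical solution $g$ could be subtracted.
\item The density $\int f\dd v$ is not known to be square integrable in $x$. Error terms quadratic in $f$, such as those produced by the relative entropy, are therefore out of reach.
\item No velocity moment of $f$ of order greater than two is available. On the other hand, estimating $Q_B(f-g,g)$ in the norm associated with $\cE$ costs $2+\gamma$ moments.
\end{enumerate}

\subsection*{Our results}

Our starting point is the work of \textsc{Lasarzik}, \textsc{Rocca} and \textsc{Rossi} \cite{LRR} on damage in viscoelastic solids. Their weak solutions, modelled on those of \cite{HK}, satisfy a one-sided variational inequality and an upper energy inequality. They prove weak-strong uniqueness by writing a relative energy as the sum of the two energies minus cross terms. The cross terms need a bound from one side only. That bound comes from the one-sided inequality, tested with a function of the strong solution which has a sign.

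Solutions with defect measure have the same structure. We apply this scheme to
\begin{equation}\label{relen}
\cR(f|g):=\cE(f)+\cE(g)-2\,\cE(\min\{f,g\})=\int_\Omega\int_{\R^3}(1+|v|^2)\,|f-g|\dd v\dd x .
\end{equation}
The energy inequality controls the first term. A lower bound for the last term follows by testing the inequality for a truncation of $f$ at height $\kappa$ with a non-negative function concentrated on $\{g=\kappa\}$, and integrating in $\kappa$. Since $\min\{f,g\}\le g$, all error terms are linear in $f$. This removes the first two obstacles. For the third, we note that a lower bound does not require an estimate of the gain term. We discard that term in collisions with deviation angle larger than $(1+|v_*|^2)^{-1/2}$, and use the smoothness of $g$ in the others.

In this way we prove weak-strong uniqueness, with a Lipschitz stability estimate, for the Boltzmann equation (Theorem~\ref{thm:B}) and for the Landau equation (Theorem~\ref{thm:L}). Proposition~\ref{prop:VPL} adds a self-consistent electric field. Theorem~\ref{thm:G} gives a rate for the grazing collision limit.

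Several tools are borrowed. The use of conservation laws to reduce an $L^1$ distance to a one-sided quantity appears in \cite{Lu,LM} for the homogeneous cutoff equation. Integration over truncation levels goes back to \textsc{Kruzhkov} \cite{Kr}. Our handling of the Landau diffusion follows \cite{Carrillo,CP}, and the separation of small jumps follows \cite{Alibaud}. The change of variables in Appendix~\ref{app:A} is the one behind the cancellation lemma of \cite{ADVW}. For weak-strong uniqueness of renormalized solutions to reaction-diffusion systems, by a different method, see \cite{Fischer}.

\section{Main results}\label{s:main}

\begin{notation}
We fix $T<\infty$ and set $\jp v=(1+|v|^2)^{1/2}$ and $\sD=\partial_t+v\cdot\nabla_x$. The space $L^1_k$ has norm $\|h\|_{L^1_k}=\int_\Omega\int_{\R^3}|h|\jp v^k\dd v\dd x$. Convolutions and the symbols $\nabla$, $D^2$ refer to $v$, and $F_*=F(v_*)$. The unit circle in $z^\perp$ is denoted by $\Sz$, with arc length $\mathrm d\omega$. Constants $C$ depend only on $\gamma$, unless a subscript says otherwise.

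We often use the bound
\begin{equation}\label{conv}
\int_{\R^3}\jp v^{-8}|v-v_*|^\alpha\dd v\le C_\alpha\jp{v_*}^\alpha\qquad(-3<\alpha\le4).
\end{equation}
For $\alpha\ge0$ it follows from $|z|\le2\jp v\jp{v_*}$. For $\alpha<0$, treat separately the region $|z|<\jp{v_*}/2$, where $\jp v\ge\jp{v_*}/2$.
\end{notation}

\subsection{Weak solutions}

We work under one of the following two assumptions.

\begin{hyp}[Boltzmann kernel]\label{h:B}
We have $Q=Q_B$ with $-3<\gamma\le2$. The function $\sfb(\theta):=b(\cos\theta)\sin\theta$ is measurable and non-negative, and
\[
\fm:=\sup_{\ell\ge1}\ \ell^{\gamma-2}\int_0^{\pi/2}\min\{1,\ell^2\theta^2\}\,\sfb(\theta)\dd\theta<\infty .
\]
\end{hyp}

\begin{hyp}[Landau kernel]\label{h:L}
We have $Q=Q_L$ with $-3\le\gamma\le0$.
\end{hyp}

\begin{remark}
If $\sfb(\theta)\le b_0\theta^{-1-2s}$ with $0<s<1$, then $\fm<\infty$ whenever $\gamma+2s\le2$. A repulsive force $r^{-q}$ with $q>2$ has $\gamma=\frac{q-5}{q-1}$ and $s=\frac1{q-1}$, so that $\gamma>-3$ and $\gamma+2s<1$. Thus Hypothesis~\ref{h:B} holds for all these forces. It also holds for hard spheres. Taking $\ell=1$ shows that $\int\theta^2\sfb\dd\theta\le3\fm$.
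\end{remark}

It is convenient to resolve $Q_B$ according to the deviation angle. For $\omega\in\Sz$ put
\[
\tau=\tan\tfrac\theta2,\qquad c_\theta=\big(\cos\tfrac\theta2\big)^{-3-\gamma},\qquad \hat v=v+\tau|z|\omega,\qquad
v'=v-\sin^2\tfrac\theta2\,z+\tfrac12\sin\theta\,|z|\omega .
\]
This $v'$ is the one in \eqref{QB}. Note that $\tau\le\min\{1,\theta\}$ and $0\le c_\theta-1\le C\theta^2$. Define
\begin{align}
Q_\theta(F,G)(v)&=\int_{\R^3}F_*|z|^\gamma\int_{\Sz}\big(c_\theta G(\hat v)-G(v)\big)\dd\omega\dd v_*,\label{Qtheta}\\
K_\theta\varphi(v,v_*)&=|z|^\gamma\int_{\Sz}\big(\varphi(v')-\varphi(v)\big)\dd\omega.\notag
\end{align}
By Appendix~\ref{app:A},
\begin{equation}\label{dual}
Q_B=\int_0^{\pi/2}\sfb(\theta)\,Q_\theta\dd\theta,\qquad
\int Q_\theta(F,G)\,\varphi\dd v=\iint F_*\,G\,K_\theta\varphi\dd v\dd v_*.
\end{equation}

For the Landau operator we set
\[
\sfa[F]=\big(|z|^{\gamma+2}\Pi\big)*F,\qquad \sfj[F]=\operatorname{div}\sfa[F]=-2\big(|z|^\gamma z\big)*F,\qquad \sfc[F]=-\operatorname{div}\sfj[F].
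\]
Thus $\sfc[F]=2(\gamma+3)|\cdot|^\gamma*F$ if $\gamma>-3$, and $\sfc[F]=8\pi F$ if $\gamma=-3$. Then
\[
Q_L(F,G)=\sfa[F]:D^2G+\sfc[F]\,G,
\]
and the adjoint of $Q_L(F,\cdot)$ is $L_F\varphi:=\sfa[F]:D^2\varphi+2\,\sfj[F]\cdot\nabla\varphi$.

We call $\beta:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is smooth, concave, non-decreasing and constant near infinity, with $\beta(0)=0$. For such $\beta$ we have $0\le r\beta'(r)\le\beta(r)$, and
\[
\Gamma_\beta(r,\hat r):=\beta(r)+\beta'(r)(\hat r-r)-\beta(\hat r)\ge0 .
\]
Let $\varphi\ge0$ have compact support in $\cZ$. The renormalized form of $\int_\cZ\varphi\,\beta'(f)\,Q(f,f)$ is, in the Boltzmann case,
\[
\cQ^\beta(f;\varphi):=\int_0^{\pi/2}\sfb(\theta)\big(J_1^\theta+J_2^\theta+J_3^\theta\big)\dd\theta,
\]
where
\begin{align*}
J_1^\theta&=2\pi(c_\theta-1)\int_\cZ\varphi\,\big(f\beta'(f)-\beta(f)\big)\,\big(|\cdot|^\gamma*f\big),\qquad
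J_2^\theta=\int_\cZ\beta(f)\int_{\R^3}f_*\,K_\theta\varphi\dd v_*,\\
J_3^\theta&=c_\theta\int_\cZ\varphi\int_{\R^3}f_*|z|^\gamma\int_{\Sz}\Gamma_\beta\big(f(v),f(\hat v)\big)\dd\omega\dd v_* .
\end{align*}
In the Landau case it is
\begin{equation}\label{renL}
\cQ^\beta(f;\varphi):=\int_\cZ\varphi\,\big(f\beta'(f)-\beta(f)\big)\,\sfc[f]+\int_\cZ\beta(f)\,L_f\varphi-\int_\cZ\varphi\,\beta''(f)\,\sfa[f]\nabla f\cdot\nabla f .
\end{equation}
In both cases the third contribution is non-negative. The first two converge absolutely if $f\in L^\infty(0,T;L^1_2)$, by \eqref{conv} and Lemma~\ref{l:angle}(c) below.

\begin{definition}[Weak solution]\label{def:weak}
Let $0\le f_0\in L^1_2$. A non-negative $f\in L^\infty(0,T;L^1_2)$ is a \emph{weak solution} of \eqref{PDE} if $t\mapsto f(t)$ is continuous in the sense of distributions, $f(t)\to f_0$ in $L^1_2$ as $t\downarrow0$, and the following hold:
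\begin{itemize}
\item the \emph{one-sided inequality}
\begin{equation}\label{onesided}
-\int_\cZ\beta(f)\,\sD\varphi\ \ge\ \cQ^\beta(f;\varphi)
\end{equation}
for all admissible $\beta$ and all $0\le\varphi\in C_c^\infty(\cZ)$;
\item the \emph{upper energy inequality}
\begin{equation}\label{UEI}
\cE(f(t))\le\cE(f_0)\qquad\text{for all }t\in(0,T).
\end{equation}
\end{itemize}
In the Landau case it is understood that, for a.a.\ $(t,x)$, the truncations $\min\{f(t,x,\cdot),\kappa\}$, $\kappa>0$, belong to $H^1_{\rm loc}(\R^3)$. They define $\nabla f$ in \eqref{renL}.
\end{definition}

By mollification, and Fatou's lemma for the third contribution, \eqref{onesided} extends to all compactly supported $\varphi\ge0$ such that $\varphi$, $\partial_t\varphi$, $\nabla_x\varphi$, $\nabla\varphi$ and $D^2\varphi$ are continuous.

\begin{remark}[Solutions with defect measure are weak solutions]\label{rmk:AV}
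The solutions of \cite{V96,AV02,AV04} start from any $f_0\ge0$ with finite mass, energy, entropy and second moment in $x$. They are continuous in time as distributions, and these four quantities stay bounded on $[0,T]$. They conserve mass, and neither their kinetic energy nor their entropy $H(f)=\iint f\log f$ exceeds its initial value. They satisfy \eqref{onesided} for all $\beta\in C^2$ with
\[
\beta(0)=0,\qquad0<\beta'(r)\le C_\beta/(1+r),\qquad\beta''<0 .
\]
The three contributions to $\cQ^\beta$ are the terms $\mathcal R_1,\mathcal R_2,\mathcal R_3$ of \cite{AV02,AV04}; see Appendix~\ref{app:A}. These solutions fit Definition~\ref{def:weak}, for the following reasons.
\begin{enumerate}
\item If $\beta$ is admissible, then $\beta(r)+\epsilon r/(1+r)$ belongs to the class above. Discard the third contribution of the added term and let $\epsilon\downarrow0$.
\item As $t\downarrow0$ we have $f(t)\rightharpoonup f_0$ in $L^1$. By the Csisz\'ar--Kullback inequality, $\|f(t)-f_0\|_{L^1}^2$ is bounded by a multiple of $H(f(t))+H(f_0)-2H\big(\frac12(f(t)+f_0)\big)$. This tends to zero, since $H(f(t))\le H(f_0)$ and $H$ is weakly lower semicontinuous along the family. Convergence in $L^1_2$ then follows from \eqref{UEI} and Scheff\'e's lemma.
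\item The matrix $\sfa[f](t,x,\cdot)$ is locally uniformly positive definite unless $f(t,x,\cdot)=0$. So finiteness of the last term in \eqref{renL}, for one $\beta$ with $\beta''<0$, gives the stated regularity of the truncations.
\end{enumerate}
\end{remark}

\subsection{Strong solutions}

\begin{definition}[Strong solution]\label{def:strong}
A non-negative $g\in C([0,T);L^1_2)$, with $g_0:=g(0)$, is \emph{regular} if the following hold:
\begin{itemize}
\item $g$, $\partial_tg$, $\nabla_xg$, $\nabla g$ and $D^2g$ are continuous in $\cZ$, and $\cE(g(t))=\cE(g_0)$ for all $t$;
\item the functions $\|g(t)\|_{L^1_4}$ and
\[
\Lambda(t):=\sup_{x,v}\ \jp v^{10}\big(|g|+|\nabla g|+|D^2g|\big)(t,x,v)
\]
are bounded on compact subsets of $(0,T)$, and $\Lambda\in L^1(0,T)$.
\end{itemize}
A regular $g$ is a \emph{strong solution} if $\sD g=Q(g,g)$ a.e.\ in $\cZ$.
\end{definition}

We require no lower bound on $g$ and no quantitative bound on its derivatives in $x$. In particular, vacuum is allowed.

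\subsection{Weak-strong uniqueness}

\begin{theorem}[Boltzmann equation]\label{thm:B}
Assume Hypothesis~\ref{h:B}. Let $f$ be a weak solution and $g$ a strong solution on $(0,T)$. Then
\[
\|f(t)-g(t)\|_{L^1_2}\le\|f_0-g_0\|_{L^1_2}\exp\Big(C\fm\int_0^t\Lambda\dd s\Big)\qquad\text{for all }t\in(0,T).
\]
In particular, $f=g$ if $f_0=g_0$.
\end{theorem}

\begin{theorem}[Landau equation]\label{thm:L}
Assume Hypothesis~\ref{h:L}. Let $f$ be a weak solution and $g$ a strong solution on $(0,T)$. Then
\[
\|f(t)-g(t)\|_{L^1_2}\le\|f_0-g_0\|_{L^1_2}\exp\Big(C\int_0^t\Lambda\dd s\Big)\qquad\text{for all }t\in(0,T).
\]
In particular, $f=g$ if $f_0=g_0$.
\end{theorem}

The proofs are given in Sections~\ref{s:B} and~\ref{s:L}.

\begin{remark}[Consequences]
As long as a strong solution exists, every solution of \cite{V96,AV02,AV04} with the same datum is classical, conserves energy and has no defect measure.

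For example, let $\Omega=\T^3$, $Q=Q_L$, $\gamma=-3$ and $\mu=e^{-|v|^2}$. Suppose that $f_0=\mu+\sqrt\mu\,h_0\ge0$ has the mass, momentum and energy of $\mu$, and that $h_0$ is small in $H^8(\T^3\times\R^3)$. \textsc{Guo} \cite{Guo} constructs a global solution $g=\mu+\sqrt\mu\,h\ge0$ for which $\jp v^{-8}\partial^\alpha_{x,v}h$ is bounded in $L^\infty_tL^2_{x,v}$ for $|\alpha|\le8$. By Sobolev embedding and the equation, $g$ is a strong solution. Hence, for these data, there is exactly one weak solution for all times.

Moreover, any bound satisfied by a weak solution passes to the strong solution with the same datum. Continuation criteria for smooth solutions, such as those of \cite{IS,HST19}, thus become regularity criteria for weak solutions with smooth data.
\end{remark}

\subsection{The grazing limit}

In \cite{AV04}, renormalized Boltzmann solutions are shown to converge, along subsequences, to a Landau solution with defect measure as collisions become grazing. Quantitative results are known in the homogeneous setting \cite{He} and near equilibrium \cite{DHYZ}. The next theorem gives a rate for large inhomogeneous data, as long as the Landau solution is smooth.

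\begin{theorem}[Rate for the grazing limit]\label{thm:G}
Let $-3<\gamma\le0$ and $\frac\pi8\int\theta^2\sfb\dd\theta=1$. Let $f$ be a weak solution of the Boltzmann equation. Let $g$ be a strong solution of the Landau equation with the same $\gamma$, of class $C^4$ in $v$, such that
\[
N:=\int_0^T\Lambda_4(t)\,\|g(t)\|_{L^1_4}\dd t<\infty,\qquad\text{where }\Lambda_4(t):=\sup_{x,v}\ \jp v^{10}\sum_{j=0}^4|D^jg|.
\]
Then, for all $t\in(0,T)$,
\[
\|f(t)-g(t)\|_{L^1_2}\le\Big(\|f_0-g_0\|_{L^1_2}+CN\int_0^{\pi/2}\theta^4\sfb\dd\theta\Big)\exp\Big(C\int_0^t\Lambda\dd s\Big).
\]
In particular, the error is $O(\eps^2)$ if $f_0=g_0$ and $\sfb$ is supported in $(0,\eps]$.
\end{theorem}

The proof is given in Section~\ref{s:G}.

\begin{remark}[Limitations]
We do not treat the Landau equation with $\gamma>0$, Boltzmann kernels with $\gamma+2s>2$, or domains with boundary. The value $\gamma=-3$ is included in Theorem~\ref{thm:L} but not in Theorem~\ref{thm:G}.
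\end{remark}

\section{Proof of Theorem~\ref{thm:B}}\label{s:B}

\subsection{Estimates at a fixed angle}

For a function $F$ of $v$ we write
\[
F^\theta:=F\,\mathbf 1_{\{\theta\jp v\le1\}},\qquad \bar F^\theta:=F-F^\theta,\qquad W_\theta(v):=\jp v^\gamma\min\{1,\theta^2\jp v^2\}.
\]
By Hypothesis~\ref{h:B},
\begin{equation}\label{W}
\int_0^{\pi/2}\sfb(\theta)\,W_\theta(v)\dd\theta\le\fm\jp v^2,\qquad\text{and}\qquad\theta^2\jp v^\gamma\le3W_\theta(v).
\end{equation}

\begin{lemma}\label{l:angle}
Let $0<\theta\le\pi/2$ and $F\ge0$.
\begin{enumerate}
\item[\rm(a)] If $\jp v^{10}(|G|+|D^2G|)\le\Lambda$, then
\[
\int|Q_\theta(F,G)|\jp v^2\dd v\le C\Lambda\,\theta^2\int F\jp v^{\gamma+2}\dd v .
\]
\item[\rm(b)] If $\varphi\in C^2(\R^3)$, then $|K_\theta\varphi|\le C\theta^2\big(|z|^{\gamma+1}|\nabla\varphi(v)|+|z|^{\gamma+2}\|D^2\varphi\|_\infty\big)$.
\item[\rm(c)] If in addition $\varphi$ is supported in $\{|v|\le R\}$, then $\int|K_\theta\varphi|\dd v\le C_R\|\varphi\|_{C^2}W_\theta(v_*)$.
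\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose first that $\theta\jp{v_*}\le1$, and let $y$ lie on the segment $[v,\hat v]$. Since $y-v\perp z$, we have $|z|\le|y-v_*|$. Hence $|y-v|\le\tau|y-v_*|\le|y|+1$, and so
\begin{equation}\label{segment}
\jp v\le3\jp y\qquad\text{for all }y\in[v,\hat v].
\end{equation}
As $\int_{\Sz}\omega\dd\omega=0$, Taylor's formula gives
\[
\Big|\int_{\Sz}\big(c_\theta G(\hat v)-G(v)\big)\dd\omega\Big|\le C\Lambda\,\theta^2(1+|z|^2)\jp v^{-10}.
\]
Together with \eqref{conv}, this proves (a) for $F^\theta$.

If $\theta\jp{v_*}>1$, then $\jp v+\jp{v'}\le2\jp v+\theta|z|\le C\theta\jp{v_*}\jp v$. We estimate the gain and loss terms separately, using \eqref{cov} for the former:
\[
\int|Q_\theta(\bar F^\theta,G)|\jp v^2\dd v\le\iint\bar F^\theta_*\,|G(v)|\,|z|^\gamma\int_{\Sz}\big(\jp{v'}^2+\jp v^2\big)\dd\omega\dd v\dd v_* .
\]
By \eqref{conv}, this is at most $C\Lambda\theta^2\int\bar F^\theta\jp v^{\gamma+2}\dd v$.

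(b) Use Taylor's formula, with $|v'-v|=|z|\sin\frac\theta2$ and $\int_{\Sz}(v'-v)\dd\omega=-2\pi\sin^2\frac\theta2\,z$.

(c) Let $\theta\jp{v_*}\le1$. Then $|v-v'|=\tau|v'-v_*|\le|v'|+1$, so $K_\theta\varphi$ vanishes for $|v|>2R+1$. Now apply (b) and \eqref{conv}. If $\theta\jp{v_*}>1$, then \eqref{cov} and \eqref{conv} give
\[
\int|K_\theta\varphi|\dd v\le2\pi(c_\theta+1)\int|z|^\gamma|\varphi|\dd v\le C_R\|\varphi\|_\infty\jp{v_*}^\gamma .\qedhere
\]
\end{proof}

Let $g$ be regular. By (a) and $\gamma+2\le4$, the integral $Q_B(g,g)=\int\sfb\,Q_\theta(g,g)\dd\theta$ converges absolutely in $L^1_2$, locally uniformly in $t\in(0,T)$.

\subsection{Relative energy inequality}

We allow the comparison function to solve the equation only approximately. This will be needed in Section~\ref{s:G}.

\begin{proposition}\label{prop:REI}
Assume Hypothesis~\ref{h:B}. Let $f$ be a weak solution, and let $g$ be regular with
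\[
S:=\sD g-Q_B(g,g)\in L^1(0,T;L^1_2).
\]
Then $\cR(t):=\cR(f(t)|g(t))$ satisfies, for all $t\in(0,T)$,
\begin{equation}\label{REI}\tag{REI}
\cR(t)\le\Big(\cR(f_0|g_0)+2\int_0^t\|S\|_{L^1_2}\dd s\Big)\exp\Big(C\fm\int_0^t\Lambda\dd s\Big).
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
m=\min\{f,g\},\qquad p=f-m,\qquad n=g-m,\qquad h=p+n=|f-g| .
\]
For $\delta\in(0,1)$, let $\varrho_\delta$, $\beta_\kappa$ and $\Phi$ be the functions of Appendix~\ref{app:B}, and put
\[
M=\Phi(f,g),\qquad\lambda=\Phi_r(f,g),\qquad e=M-\lambda f-(1-\lambda)g .
\]
By Lemma~\ref{l:min},
\begin{equation}\label{Mprop}
0\le\lambda\le1,\qquad0\le M-m\le2\delta,\qquad0\le e\le2\delta,\qquad\lambda f\le g+2\delta .
\end{equation}

We use test functions of the form
\begin{equation}\label{test}
\varphi=\eta(t)\,\zeta(x)\,w_R(v),\qquad w_R(v)=\jp v^2\chi(v/R),\qquad R\ge1 .
\end{equation}
Here $\eta\in C_c^\infty(0,T)$, $\zeta\in C_c^\infty(\Omega)$ and $\chi\in C_c^\infty(\R^3)$ take values in $[0,1]$, and $\chi$ is fixed with $\chi=1$ on the unit ball. Then
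\begin{equation}\label{testbounds}
0\le\varphi\le\eta\jp v^2,\qquad|\nabla\varphi|\le C\eta\jp v,\qquad|D^2\varphi|\le C\eta .
\end{equation}
Constants $C_\varphi$ may depend on $\varphi$, $f$, $g$ and $\fm$, but not on $\delta$, $\theta$, or the parameter $\eps$ below.

\medskip\noindent
\emph{\textbf{Claim 1:} For fixed $\varphi$ and $\delta$, as $\eps\downarrow0$,}
\begin{equation}\label{claim1}
-\int_\cZ M\,\sD\varphi\ge\int_\eps^{\pi/2}\sfb\int_\cZ\varphi\,\big[\lambda Q_\theta(f,f)+(1-\lambda)Q_\theta(g,g)\big]\dd\theta-\int_\cZ\varphi|S|-o(1).
\end{equation}

Apply \eqref{onesided} with $\beta=\beta_\kappa$ and the non-negative test function
\[
\varphi_\kappa:=\varphi\,\varrho_\delta(\kappa-g).
\]
It vanishes unless $0\le\kappa\le\kappa_0:=1+\max_{\operatorname{supp}\varphi}g$. In this range, $\beta_\kappa$ and the $C^2$ norm of $\varphi_\kappa$ in $v$ are uniformly bounded.

For $\theta<\eps$ we discard $J_3^\theta\ge0$. By \eqref{conv}, \eqref{W} and Lemma~\ref{l:angle}(c),
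\[
\int_0^\eps\sfb\,\big(|J_1^\theta|+|J_2^\theta|\big)\dd\theta\le C_{\varphi,\delta}\int_\cZ f\int_0^\eps\sfb\,W_\theta\dd\theta .
\]
The right-hand side does not depend on $\kappa$. It tends to zero with $\eps$, by \eqref{W} and dominated convergence.

For $\theta\ge\eps$ we use the algebraic identity
\[
\beta'(r)(c_\theta\hat r-r)=(c_\theta-1)\big(r\beta'(r)-\beta(r)\big)+\big(c_\theta\beta(\hat r)-\beta(r)\big)+c_\theta\Gamma_\beta(r,\hat r).
\]
Together with \eqref{dual}, it gives
\[
J_1^\theta+J_2^\theta+J_3^\theta=\int_\cZ\varphi_\kappa\,\beta_\kappa'(f)\,Q_\theta(f,f).
\]
Here and below, the factor in front of $Q_\theta(f,f)$ is placed inside the integral \eqref{Qtheta}. The gain part is non-negative. The loss part is integrable, because $f\beta_\kappa'(f)$ is bounded and $\int_\eps^{\pi/2}\sfb\dd\theta<\infty$. We may therefore integrate in $\kappa$ and use Tonelli's theorem. By \eqref{Phi},
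\[
\int\beta_\kappa(f)\,\sD\varphi_\kappa\dd\kappa=M\,\sD\varphi+\varphi(1-\lambda)\,\sD g,\qquad\int\varphi_\kappa\,\beta_\kappa'(f)\dd\kappa=\varphi\lambda .
\]
Finally, $\sD g=S+\int_\eps^{\pi/2}\sfb\,Q_\theta(g,g)\dd\theta+o(1)$ in $L^1(\operatorname{supp}\varphi)$, by Lemma~\ref{l:angle}(a). This proves \eqref{claim1}.

\medskip\noindent
\emph{\textbf{Claim 2:} For every $\theta$, almost everywhere on $\operatorname{supp}\varphi$,}
\begin{equation}\label{claim2}
\begin{aligned}
\lambda Q_\theta(f,f)+(1-\lambda)Q_\theta(g,g)\ge{}&Q_\theta(m+p^\theta,M)-|Q_\theta(n^\theta-p^\theta,g)|\\
&-2\pi(g+2\delta)\,\big(|\cdot|^\gamma*\bar h^\theta\big)-C\delta\theta^2\,\big(|\cdot|^\gamma*f\big).
\end{aligned}
\end{equation}

Write $[G]:=c_\theta G(\hat v)-G(v)$, and let $\lambda$, $e$ be evaluated at $v$. Since $\Phi$ is jointly concave and $\Phi_k=1-\Phi_r$,
\[
M(\hat v)-M(v)\le\lambda\big(f(\hat v)-f(v)\big)+(1-\lambda)\big(g(\hat v)-g(v)\big).
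\]
Multiply by $c_\theta$ and add $(c_\theta-1)(M-e)=(c_\theta-1)(\lambda f+(1-\lambda)g)$. This gives
\begin{equation}\label{Kato}
\lambda[f]+(1-\lambda)[g]\ge[M]-(c_\theta-1)e .
\end{equation}
Next, insert $f_*=(m+p^\theta+\bar p^\theta)_*$ and $g_*=(m+n^\theta+\bar n^\theta)_*$:
\begin{align*}
\lambda f_*[f]+(1-\lambda)g_*[g]={}&(m+p^\theta)_*\big(\lambda[f]+(1-\lambda)[g]\big)+(1-\lambda)(n^\theta-p^\theta)_*[g]\\
&+\bar p^\theta_*\,\lambda[f]+\bar n^\theta_*\,(1-\lambda)[g].
\end{align*}
In the first term we use \eqref{Kato}, $e\le2\delta$ and $m+p^\theta\le f$. In the last two we discard the gain parts:
\[
\lambda[f]\ge-\lambda f\ge-(g+2\delta),\qquad(1-\lambda)[g]\ge-g .
\]
Multiplying by $|z|^\gamma$ and integrating in $\omega$ and $v_*$, we obtain \eqref{claim2}.

\medskip\noindent
\emph{\textbf{Claim 3:} In the sense of distributions on $(0,T)$,}
\begin{equation}\label{claim3}
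\frac{\mathrm d}{\mathrm dt}\cE(m)\ge-C\fm\Lambda\cR-\|S\|_{L^1_2}.
\end{equation}

Fix $(t,x)$, multiply \eqref{claim2} by $\varphi$ and integrate in $v$. Call the four resulting terms $I_1,\dots,I_4$, taken without their minus signs. The function $M\le g+2\delta$ is bounded, so \eqref{dual} applies to $I_1$. By \eqref{Mprop} and Lemma~\ref{l:angle}(c), we can replace $M$ by $m$ at a small cost:
\[
I_1\ge\iint m_*m\,K_\theta\varphi\dd v\dd v_*+\iint p^\theta_*\,m\,K_\theta\varphi\dd v\dd v_*-C_\varphi\delta\int fW_\theta\dd v .
\]
Since $m\le g\le\Lambda\jp v^{-10}$, Lemma~\ref{l:angle}(b), \eqref{testbounds} and \eqref{conv} give
\begin{equation}\label{mK}
\int m\,|K_\theta\varphi|\dd v\le C\eta\Lambda\,\theta^2\jp{v_*}^{\gamma+2}.
\end{equation}
On the support of $p^\theta_*$ we have $\theta^2\jp{v_*}^{\gamma+2}=W_\theta(v_*)$. So the second integral in the bound for $I_1$ is at least $-C\eta\Lambda\int p^\theta W_\theta\dd v$.

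For $I_2$ we apply Lemma~\ref{l:angle}(a) to $n^\theta$ and $p^\theta$. For $I_3$ and $I_4$ we use \eqref{conv} and \eqref{W}, noting that $W_\theta=\jp v^\gamma$ on the support of $\bar h^\theta$. We find
\[
I_2\le C\eta\Lambda\int h^\theta W_\theta\dd v,\qquad I_3\le(C\eta\Lambda+C_\varphi\delta)\int\bar h^\theta W_\theta\dd v,\qquad I_4\le C_\varphi\delta\int fW_\theta\dd v .
\]

Now integrate these estimates against $\sfb\dd\theta\dd x\dd t$, use \eqref{W}, and insert the result in \eqref{claim1}. Letting first $\eps\downarrow0$ and then $\delta\downarrow0$, we get
\begin{equation}\label{local}
-\int_\cZ m\,\sD\varphi\ge\int_0^{\pi/2}\sfb\int_\cZ\int_{\R^3}m_*m\,K_\theta\varphi\dd v_*\dd\theta-\int_0^T\eta\,\big(C\fm\Lambda\cR+\|S\|_{L^1_2}\big)\dd t .
\end{equation}

It remains to remove the cutoffs. If $\Omega=\T^3$, take $\zeta=1$. If $\Omega=\R^3$, let $\zeta\to1$ with $\|\nabla_x\zeta\|_\infty\to0$, for fixed $R$. Then let $R\to\infty$. The bound behind \eqref{mK} is pointwise and uniform in $\zeta$ and $R$. Since $m_*\le g_*$ and $\gamma+2\le4$, it provides an integrable majorant for the first integral on the right of \eqref{local}. A direct computation gives
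\[
K_\theta\big(\jp\cdot^2\big)=2\pi\sin^2\tfrac\theta2\,|z|^\gamma\big(|v_*|^2-|v|^2\big).
\]
This is antisymmetric in $(v,v_*)$, so that integral tends to zero. The left-hand side of \eqref{local} tends to $-\int\eta'\,\cE(m)\dd t$. This proves \eqref{claim3}.

\medskip\noindent
\emph{\textbf{Conclusion of the proof.}}
Integrate \eqref{claim3} between almost any two times $t_0<t$, and let $t_0\downarrow0$. Both $f$ and $g$ attain their initial data in $L^1_2$, so $\cE(m(t_0))\to\cE(\min\{f_0,g_0\})$. We combine the result with \eqref{relen}, the upper energy inequality \eqref{UEI}, and $\cE(g(t))=\cE(g_0)$. For a.a.\ $t$,
\[
\cR(t)\le\cR(f_0|g_0)+2\int_0^t\big(C\fm\Lambda\cR+\|S\|_{L^1_2}\big)\dd s .
\]
As $\cR$ is bounded and $\Lambda\in L^1(0,T)$, Gronwall's lemma gives \eqref{REI} for a.a.\ $t$. It extends to every $t$, because $f-g$ is continuous in time as a distribution and the norm is lower semicontinuous.
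\end{proof}

\noindent\textbf{Conclusion of the proof of Theorem~\ref{thm:B}.} Apply Proposition~\ref{prop:REI} with $S=0$.\qed

\section{Proof of Theorem~\ref{thm:L}}\label{s:L}

\subsection{Relative energy inequality}

We keep the notation $m,p,M,\lambda,e,\varphi_\kappa$ of the previous proof, with $\varphi$ as in \eqref{test}. Write $\sfa=\sfa[f]$ and $\sfj=\sfj[f]$. By \eqref{conv} and $\gamma\le0$, the coefficients $\sfa$, $\sfj$ and $\sfc[f]$ belong to $L^1_{\rm loc}(\cZ)$. For any $F$ we also have
\begin{equation}\label{QLest}
\int|Q_L(F,g)|\jp v^2\dd v\le C\Lambda\int|F|\jp v^{\gamma+2}\dd v .
\end{equation}
This follows from \eqref{conv}. When $\gamma=-3$, the term $\sfc[F]g=8\pi Fg$ is estimated directly.

\medskip\noindent
\emph{\textbf{Claim 1:} We have}
\begin{equation}\label{KatoL}
-\int_\cZ m\,\sD\varphi\ge\int_\cZ m\,L_f\varphi-\int_\cZ\varphi\,|Q_L(f-g,g)| .
\end{equation}

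Apply \eqref{onesided} with $\beta_\kappa$ and $\varphi_\kappa$, and integrate in $\kappa$. By Lemma~\ref{l:min},
\[
\vartheta:=-\Phi_{rr}(f,g)=-\Phi_{kk}(f,g)=\Phi_{rk}(f,g)\ge0 .
\]
The left-hand side of \eqref{onesided} becomes $-\int_\cZ\big(M\,\sD\varphi+\varphi(1-\lambda)\sD g\big)$. The three integrands of \eqref{renL} become
\begin{align*}
I_1&=\varphi\,(\lambda f-M)\,\sfc[f]=-\varphi\,\big((1-\lambda)g+e\big)\,\sfc[f],\\
I_2&=M\,L_f\varphi+2(1-\lambda)\,\sfa\nabla g\cdot\nabla\varphi+\varphi(1-\lambda)\,L_fg-\varphi\,\vartheta\,\sfa\nabla g\cdot\nabla g,\\
I_3&=\varphi\,\vartheta\,\sfa\nabla f\cdot\nabla f .
\end{align*}

Fix $(t,x)$ outside a null set. Near the support of $\varphi$, the function $\lambda$ depends on $f$ only through a truncation. Hence $\lambda\in H^1\cap L^\infty$ there, with $\nabla(1-\lambda)=\vartheta\,\nabla(f-g)$. The field $\varphi\,\sfa\nabla g$ has compact support and lies in $L^2(\R^3)$, because $|z|^{\gamma+2}\in L^2_{\rm loc}$. Its divergence lies in $L^1(\R^3)$. We may therefore integrate by parts:
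\[
\int(1-\lambda)\,\sfa\nabla g\cdot\nabla\varphi\dd v=-\int\varphi\,\Big[(1-\lambda)\big(\sfa:D^2g+\sfj\cdot\nabla g\big)+\vartheta\,\sfa\nabla g\cdot\nabla(f-g)\Big]\dd v .
\]
When we insert this in $I_2$, the terms with $\sfj\cdot\nabla g$ cancel, and the terms with $\vartheta$ combine with $I_3$ into a square:
\[
\int(I_2+I_3)\dd v=\int\Big[M\,L_f\varphi-\varphi(1-\lambda)\,\sfa:D^2g+\varphi\,\vartheta\,\sfa\nabla(f-g)\cdot\nabla(f-g)\Big]\dd v .
\]
We discard the last term, add $I_1$, and integrate in $(t,x)$. This gives
\[
-\int_\cZ M\,\sD\varphi\ge\int_\cZ M\,L_f\varphi+\int_\cZ\varphi(1-\lambda)\big(\sD g-Q_L(f,g)\big)-\int_\cZ\varphi\,e\,\sfc[f].
\]
Since $\sD g=Q_L(g,g)$, letting $\delta\downarrow0$ and using \eqref{Mprop} yields \eqref{KatoL}.

\medskip\noindent
\emph{\textbf{Claim 2:} In the sense of distributions on $(0,T)$, $\frac{\mathrm d}{\mathrm dt}\cE(m)\ge-C\Lambda\cR$.}

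By \eqref{QLest} and $\gamma\le0$, the last integral in \eqref{KatoL} is at most $C\int\eta\Lambda\cR\dd t$. Next write $L_f=L_m+L_p$. For $F\ge0$, \eqref{testbounds} gives
\[
|L_F\varphi|\le C\eta\int F_*\big(|z|^{\gamma+2}+|z|^{\gamma+1}\jp v\big)\dd v_* .
\]
Since $m\le\Lambda\jp v^{-10}$, it follows from \eqref{conv} that
\begin{equation}\label{mL}
\int m\,|L_F\varphi|\dd v\le C\eta\Lambda\int F\jp v^{\gamma+2}\dd v .
\end{equation}
With $F=p$, this bounds $\int_\cZ m\,|L_p\varphi|$ by $C\int\eta\Lambda\cR\dd t$. With $F=m$, the same pointwise majorant allows us to let $\zeta\to1$ and $R\to\infty$ as before. The limit of $\int m\,L_m(w_R)\dd v$ is
\[
4\iint m\,m_*\,|z|^\gamma\big(|v_*|^2-|v|^2\big)\dd v\dd v_*=0 .
\]
This integral converges absolutely also for $\gamma=-3$, since $\big||v_*|^2-|v|^2\big|\le|z|(|z|+2|v|)$. The claim follows.

\medskip\noindent
\textbf{Conclusion of the proof of Theorem~\ref{thm:L}.} Claim 2 is \eqref{claim3} with $\fm=1$ and $S=0$. The last step in the proof of Proposition~\ref{prop:REI} now applies unchanged.\qed

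\subsection{Extension to a self-consistent field}

Let $\Omega=\T^3$ and $\mathsf k\in L^1(\T^3;\R^3)$, and set $E[f](x)=\iint\mathsf k(x-y)f(y,v)\dd v\dd y$. Consider
\begin{equation}\label{VPL}
\sD f+E[f]\cdot\nabla f=Q_L(f,f).
\end{equation}
If $\mathsf k$ is the periodic Coulomb force and $\gamma=-3$, this is the Vlasov--Poisson--Landau system. We define weak and strong solutions of \eqref{VPL} as in Section~\ref{s:main}, with three changes. In \eqref{onesided}, $\sD\varphi$ is replaced by $\sD\varphi+E[f]\cdot\nabla\varphi$. The functional $\cE$ is replaced by the total mass. The initial datum need only be attained in $L^1$.

\begin{proposition}\label{prop:VPL}
Let $-3\le\gamma\le-2$. If $f$ is a weak solution and $g$ a strong solution of \eqref{VPL}, then for all $t\in(0,T)$
\[
\|f(t)-g(t)\|_{L^1}\le\|f_0-g_0\|_{L^1}\exp\Big(C\big(1+\|\mathsf k\|_{L^1}\big)\int_0^t\Lambda\dd s\Big).
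\]
\end{proposition}

\begin{proof}
Take $\varphi=\eta(t)\chi(v/R)$. Since $E[f]\in L^\infty(0,T;L^1(\T^3))$, the proof of Claim 1 applies with $\sD+E[f]\cdot\nabla$ in place of $\sD$. It gives
\[
-\int_\cZ m\,\big(\sD\varphi+E[f]\cdot\nabla\varphi\big)\ge\int_\cZ m\,L_f\varphi-\int_\cZ\varphi\,\big(|Q_L(f-g,g)|+|E[f-g]|\,|\nabla g|\big).
\]
We have $|\nabla\varphi|+|D^2\varphi|\le C/R$ and $m\le\Lambda\jp v^{-10}$. So the terms containing $E[f]\cdot\nabla\varphi$ and $L_f\varphi$ vanish as $R\to\infty$. By \eqref{QLest}, $\gamma+2\le0$ and Young's inequality, the last integral is at most
\[
C\big(1+\|\mathsf k\|_{L^1}\big)\int_0^T\eta\,\Lambda\,\|f-g\|_{L^1}\dd t .
\]
We conclude as before, using $|f-g|=f+g-2m$ and the bound on the mass of $f$.
\end{proof}

\section{Proof of Theorem~\ref{thm:G}}\label{s:G}

Since $\gamma\le0$, Hypothesis~\ref{h:B} holds with $\fm\le\int\theta^2\sfb\dd\theta=8/\pi$. The Landau solution $g$ is regular, and its residual in the Boltzmann equation is
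\[
S=Q_L(g,g)-Q_B(g,g)=\int_0^{\pi/2}\sfb(\theta)\,\Big(\frac\pi8\theta^2Q_L(g,g)-Q_\theta(g,g)\Big)\dd\theta .
\]
By Proposition~\ref{prop:REI}, it suffices to prove that, for fixed $(t,x)$ and $F\ge0$,
\begin{equation}\label{consist}
\int\Big|Q_\theta(F,g)-\frac\pi8\theta^2Q_L(F,g)\Big|\jp v^2\dd v\le C\Lambda_4\,\theta^4\int F\jp v^{\gamma+4}\dd v .
\end{equation}
Indeed, taking $F=g$ then gives $\int_0^T\|S\|_{L^1_2}\dd t\le CN\int\theta^4\sfb\dd\theta$.

For $\bar F^\theta$, we estimate the two operators separately by Lemma~\ref{l:angle}(a) and \eqref{QLest}. This gives \eqref{consist}, because $\theta^2\jp v^{\gamma+2}\le\theta^4\jp v^{\gamma+4}$ on the support of $\bar F^\theta$.

For $F^\theta$, we expand $g(\hat v)$ to fourth order. The odd terms vanish on $\Sz$, and $\int_{\Sz}\omega\otimes\omega\dd\omega=\pi\,\Pi(z)$. Moreover,
\[
c_\theta=1+\frac{\gamma+3}8\theta^2+O(\theta^4),\qquad c_\theta\tau^2=\frac{\theta^2}4+O(\theta^4).
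\]
Bounding the remainder by means of \eqref{segment}, we obtain
\[
\int_{\Sz}\big(c_\theta g(\hat v)-g(v)\big)\dd\omega=\frac\pi8\theta^2\Big(|z|^2\,\Pi(z):D^2g+2(\gamma+3)g\Big)+O\big(\Lambda_4\theta^4(1+|z|^4)\jp v^{-10}\big).
\]
Multiply by $F^\theta_*|z|^\gamma$ and integrate in $v_*$. The main term gives $\frac\pi8\theta^2Q_L(F^\theta,g)$. By \eqref{conv}, the remainder satisfies the bound in \eqref{consist}.\qed

\appendix

\section{The collision operator at a fixed angle}\label{app:A}

\begin{lemma}
Fix $v_*$ and $\theta$. For every Borel function $H\ge0$ on $\R^3\times\R^3$,
\begin{equation}\label{cov}
\int_{\R^3}|z|^\gamma\int_{\Sz}H(v,v')\dd\omega\dd v=c_\theta\int_{\R^3}|z|^\gamma\int_{\Sz}H(\hat v,v)\dd\omega\dd v .
\end{equation}
\end{lemma}

\begin{proof}
Write $z=\rho u$ with $|u|=1$. Then $v'-v_*=\rho'u'$, where
\[
\rho'=\rho\cos\tfrac\theta2,\qquad u'=\cos\tfrac\theta2\,u+\sin\tfrac\theta2\,\omega .
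\]
Conversely, $u=\cos\frac\theta2\,u'+\sin\frac\theta2\,\omega'$ for a unit vector $\omega'\perp u'$, and hence $v=v'+\tau\rho'\omega'$. The rotation group acts transitively on pairs of unit vectors at angle $\theta/2$. The measures $\mathrm du\dd\omega$ and $\mathrm du'\dd\omega'$ on these pairs are both invariant and have the same mass, so they coincide. Finally, $\rho^{2+\gamma}\dd\rho=c_\theta(\rho')^{2+\gamma}\dd\rho'$. Renaming $v'$ as $v$ gives \eqref{cov}.
\end{proof}

The second identity in \eqref{dual} is \eqref{cov} with $H(v,v')=G(v)\varphi(v')$.

For the first, let $F,H\ge0$ and multiply the left-hand side below by an arbitrary non-negative function of $v$. Integrate in $v$, exchange pre- and post-collisional variables, and apply \eqref{cov}. This shows that, for a.a.\ $v$,
\[
\iint|z|^\gamma b\,F(v_*')\,H(v',v)\dd\sigma\dd v_*=\int_0^{\pi/2}\sfb\,c_\theta\int F_*|z|^\gamma\int_{\Sz}H(\hat v,v)\dd\omega\dd v_*\dd\theta .
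\]
Take $b$ supported away from $\theta=0$ and $H(v',v)=G(v')$. This gives the first identity in \eqref{dual}; for singular $b$, both sides are defined by removing the angular cutoff.

The choices $H=1$ and $H(v',v)=\Gamma_\beta(f(v),f(v'))$ identify $J_1^\theta$ and $J_3^\theta$ with the first and third terms of the decomposition in \cite{AV02}. The term $J_2^\theta$ is the weak form of the second one, $Q_B(f,\beta(f))$.

\section{Smoothing the minimum}\label{app:B}

Fix $0\le\varrho\in C_c^\infty(0,1)$ with $\int\varrho=1$, and let $\varrho_\delta=\delta^{-1}\varrho(\cdot/\delta)$. For $r,k,\kappa\ge0$ define
\begin{equation}\label{Phi}
\beta_\kappa(r)=\int\min\{r,\kappa+y\}\,\varrho_\delta(y)\dd y,\qquad\Phi(r,k)=\int_0^\infty\beta_\kappa(r)\,\varrho_\delta(\kappa-k)\dd\kappa .
\end{equation}

\begin{lemma}\label{l:min}
Each $\beta_\kappa$ is admissible. The function $\Phi$ is smooth and jointly concave, and
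\begin{gather*}
\Phi_r=1-\Phi_k\in[0,1],\qquad\Phi_{rr}=\Phi_{kk}=-\Phi_{rk}\le0,\qquad\Phi_r=0\ \text{ if }r\ge k+2\delta,\\
0\le\Phi-\min\{r,k\}\le2\delta,\qquad0\le\Phi-r\Phi_r-k\Phi_k\le2\delta,\qquad r\Phi_r\le k+2\delta .
\end{gather*}
\end{lemma}

\begin{proof}
The function $\beta_\kappa$ is an average of the concave non-decreasing functions $\min\{\cdot,\kappa+y\}$, which vanish at $0$. It is constant for $r\ge\kappa+\delta$. It is smooth, since $\beta_\kappa''(r)=-\varrho_\delta(r-\kappa)$.

Let $\tilde\varrho=\varrho_\delta*\varrho_\delta$, a probability density supported in $(0,2\delta)$. Then
\[
\Phi(r,k)=k+\Psi(r-k),\qquad\text{where }\Psi(\xi)=\int\min\{\xi,y\}\,\tilde\varrho(y)\dd y .
\]
We have
\[
\Psi'(\xi)=\int_\xi^\infty\tilde\varrho\dd y,\qquad\Psi''=-\tilde\varrho,\qquad\Psi(\xi)-\xi\Psi'(\xi)=\int_{-\infty}^\xi y\,\tilde\varrho(y)\dd y\in[0,2\delta].
\]
All the assertions follow from these formulas.
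\end{proof}

\end{document}
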